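\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\cB{\mathcal{B}}
\newcommand\cH{\mathcal{H}}
\newcommand\cM{\mathcal{M}}
\newcommand\cS{\mathcal{S}}
\newcommand\one{\mathbf{1}}
\newcommand\eps{\varepsilon}
\renewcommand\Re{\operatorname{Re}}
\newcommand\tr{\operatorname{tr}}
\newcommand\supp{\operatorname{supp}}
\newcommand\dist{\operatorname{dist}}

\title[Hausdorff--Young inequality on semisimple groups]
{The Hausdorff--Young inequality:\\ best constant on semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

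\begin{document}

\begin{abstract}
Let $G$ be a connected semisimple Lie group with finite center and let $K$ be a maximal compact subgroup. We prove that, for every $1<p<2$, the $L^p$ Fourier transform of $G$ has the same norm as that of the Euclidean space of dimension $\dim G/K$. The result extends to every connected unimodular Lie group whose semisimple quotient has finite center. Using an addition formula in place of the group, we also find the best constant for the Jacobi transform of hyperbolic space in any real dimension $d\ge2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a unimodular Lie group and let $L_f$ be the operator of left convolution by $f$ on $L^2(G)$. The Hausdorff--Young inequality of Kunze \cite{Ku} reads
\begin{equation}\label{HY}
\|L_f\|_q:=\tau\bigl(|L_f|^q\bigr)^{1/q}\le\|f\|_p\,.
\end{equation}
Here $1<p<2$, $\frac1p+\frac1q=1$, and $\tau$ is the Plancherel trace. If $G$ is of type I, for instance semisimple, then
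$$
\|L_f\|_q^q=\int_{\widehat G}\tr|\pi(f)|^q\,d\pi ,
$$
where $d\pi$ is the Plancherel measure. Let $H_p(G)$ be the best constant in \eqref{HY}. Babenko \cite{Ba}, for even integers $q$, and Beckner \cite{Be}, in general, proved that
$$
H_p(\R^d)=A_p^{\,d},\qquad A_p=\bigl(p^{1/p}q^{-1/q}\bigr)^{1/2}.
$$

The problem of computing $H_p(G)$ for noncommutative groups goes back to Russo \cite{R1}. It is known that $H_p(G)<1$ exactly when $G$ has no compact open subgroup \cite{Fo}. Upper bounds for nilpotent groups and for group extensions can be found in \cite{R2,BSL,Fu}. When $q$ is an even integer, \eqref{HY} follows from Young's convolution inequality \cite{KR}, so that the work of Satomi \cite{Sa} on the latter gives $H_p(G)\le A_p^{\,\dim G/K}$ for the groups considered below. Cowling, Martini, M\"uller and Parcet \cite{CMMP} proved the universal lower bound $H_p(G)\ge A_p^{\,\dim G}$ and asked for the best constants for Gelfand pairs. To our knowledge, $H_p(G)$ has not been determined for any noncompact semisimple group and any $q$ other than an even integer.

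Our main result is the formula
\begin{equation}\label{main}
H_p(G)=A_p^{\,\dim G-\dim K}\qquad\forall\;1<p<2,
\end{equation}
where $G$ is a connected semisimple Lie group with finite center and $K$ is a maximal compact subgroup. For example $H_p(SL(2,\R))=p^{1/p}q^{-1/q}$. More generally, we prove \eqref{main} for every connected unimodular Lie group whose quotient by its radical has finite center. This covers all connected unimodular linear groups. The same constant is optimal for the spherical transform of a Riemannian symmetric space of noncompact type, in any rank.

Anker, Ayadi and Sifi \cite{AAS} build a convolution for Opdam's functions. They leave the symmetric theory, compute the additional components from the addition formula for Jacobi functions, and control the resulting signed kernel by the mass of its modulus in each variable. Our argument bears some resemblance to theirs. We expand $L_f$ as a matrix indexed by $G/S$, where $S=AN$ in the semisimple case. This is the operator counterpart of the addition formula for spherical functions, written as an integral over $K$. The entries are convolution operators on $S$, with no sign and no symmetry, and we control them through a nonnegative kernel with known marginals.

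Two further ingredients are needed. The first is a Hausdorff--Young inequality for integral operators which carries the constant $A_p$. Its proof adapts to Schatten norms the monotone flow of Janson \cite{Ja}, in the form of the Gaussian tilting used by Eldan \cite{El}. The second is the transference inequality
$$
\|L_f\|_q\le\bigl\|u_1\,L_f\,u_2^{2/q-1}\bigr\|_{\cS_q},
$$
where $u_1,u_2$ are weights of norm one in $L^2(G)$. Related arguments with F{\o}lner cutoffs are used for amenable groups in \cite{NR,CS}. The use of two different weights, one of them with a negative exponent, is what allows $G$ to be nonamenable.

In the last part we work without a group. The addition formula still makes sense when the dimension of hyperbolic space is a real number $d\ge2$, and we use it to show that the corresponding Jacobi transform has norm $A_p^{\,d}$.

Section 2 collects the tools that we quote. The inequality for integral operators is proved in Section 3. In Section 4 we extend it to solvable groups and transfer it to $G$. Formula \eqref{main} is obtained in Section 5, and Section 6 treats the Jacobi transform.

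\section{Preliminaries}

We fix $1<p<2$ and its conjugate exponent $q$. Lie groups are second countable and Hilbert spaces are separable. The Euclidean Fourier transform is $\widehat g(\xi)=\int g(x)e^{-2\pi ix\cdot\xi}dx$, so that $\|\widehat g\|_q=A_p^{\,d}\|g\|_p$ for Gaussians on $\R^d$. In a mixed norm such as $L^p_uL^q_y$, the norm written last is taken first. Minkowski's inequality then reads $\|\cdot\|_{L^q_yL^p_u}\le\|\cdot\|_{L^p_uL^q_y}$.

If $\cM$ is a von Neumann algebra with a normal faithful semifinite trace, $L^r(\cM)$ denotes its noncommutative Lebesgue space (see \cite{PX}). For $\cM=B(\cH)$ this is the Schatten class $\cS_r=\cS_r(\cH)$, and $\|T\|_q\le\|T\|_2$. For the von Neumann algebra generated by the left translations of a unimodular group $G$, the trace is determined by $\tau(L_f^*L_f)=\|f\|_2^2$. We set
$$
H_p(G)=\sup\bigl\{\|L_f\|_q\,:\,f\in C_c(G),\ \|f\|_p=1\bigr\}.
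$$
This number does not depend on the normalization of the Haar measure.

We use Stein interpolation in the following form.

\begin{lemma}\label{interp}
Let $\Lambda_\zeta:\cS_2\to L^2(\cM)\cap\cM$ be an entire family of bounded linear maps, uniformly bounded for $0\le\Re\zeta\le1$. Assume that $\|\Lambda_\zeta Y\|_2\le\|Y\|_2$ if $\Re\zeta=0$ and that $\|\Lambda_\zeta Y\|_\infty\le\|Y\|_\infty$ if $\Re\zeta=1$. Then $\|\Lambda_{1-2/q}Y\|_q\le\|Y\|_q$ for every $Y\in\cS_2$.
\end{lemma}

\begin{proof}
By density, we may assume that $Y=U|Y|$ has finite rank and that $\|Y\|_q=1$. The function $\zeta\mapsto\Lambda_\zeta\bigl(U|Y|^{q(1-\zeta)/2}\bigr)$ has norm at most one in $L^2(\cM)$ on the line $\Re\zeta=0$, and in $\cM$ on the line $\Re\zeta=1$. The claim follows from the isometric identity $[L^2(\cM),\cM]_{1-2/q}=L^q(\cM)$.
\end{proof}

Let $X,X'$ be $\sigma$--finite measure spaces and let $k\in L^2(X\times X';\cS_2(\cH))$. We denote by $T_k:L^2(X';\cH)\to L^2(X;\cH)$ the Hilbert--Schmidt operator with kernel $k$. The inequality of Russo \cite{R2} and Fournier--Russo \cite{FR} states that
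\begin{equation}\label{FR}
\|T_k\|_q^2\le\bigl\|\,\|k(x,y)\|_q\bigr\|_{L^q_xL^p_y}\;\bigl\|\,\|k(x,y)\|_q\bigr\|_{L^q_yL^p_x}\,.
\end{equation}
If $X=X'$ is a unimodular group, we may substitute $x=gy$ and apply Minkowski's inequality to both factors. This gives
\begin{equation}\label{rough}
\|T_k\|_q\le\bigl\|\,\|k(gy,y)\|_q\bigr\|_{L^p_gL^q_y}\,.
\end{equation}
On $X=X'=\R$, kernels of product form satisfy the Kato--Seiler--Simon inequality
\begin{equation}\label{KSS}
k(x,y)=g(x-y)\,b(y)\quad\Longrightarrow\quad\|T_k\|_q\le\|\widehat g\|_q\,\|b\|_{L^q(\R;\cS_q)}
\end{equation}
for scalar $g$ and matrix valued $b$. As in the scalar case \cite[Theorem 4.1]{Si}, it follows by bilinear interpolation between the exponents $2$ and $\infty$.

On a group $S$ which need not be unimodular, $ds$ and $|\cdot|$ refer to a left Haar measure. The modular function $\Delta$ is defined by $\int\phi(sg)\,ds=\Delta(g)^{-1}\int\phi(s)\,ds$. Thus $\Delta(s)^{-1}ds$ is the image of $ds$ under inversion and is a right Haar measure. If $S$ is amenable, then for every compact $C\subset S$ and every $\eps>0$ there is a compact set $F$ of positive measure such that
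\begin{equation}\label{leptin}
|C^{-1}F|\le(1+\eps)\,|F|
\end{equation}
(see \cite{EG}).

Finally, for a connected Lie group $G$, let $r(G)$ be the codimension of its maximal compact subgroups. By \cite{Iw},
\begin{equation}\label{index}
r(G)=r(N)+r(G/N)
\end{equation}
for every closed connected normal subgroup $N$.

\section{Hausdorff--Young inequality for integral operators}

The aim of this section is to insert the constant $A_p$ into \eqref{rough} when the group is $\R$.

\begin{theorem}\label{kernel}
Let $k\in L^2(\R^2;\cS_2(\cH))$. Then
$$
\|T_k\|_q\le A_p\,\Bigl(\int_\R\Bigl(\int_\R\|k(y+u,y)\|_q^q\,dy\Bigr)^{p/q}du\Bigr)^{1/p}.
$$
\end{theorem}

We begin with two lemmas about matrices. Consider $\Phi(T)=\tr|T|^q$ on the real vector space $M_n(\C)$. We have $\Phi(T)=\frac12\tr|\widetilde T|^q$, where $\widetilde T=\bigl(\begin{smallmatrix}0&T\\T^*&0\end{smallmatrix}\bigr)$. Recall that, for $\phi\in C^2(\R)$, the function $H\mapsto\tr\phi(H)$ is of class $C^2$ on Hermitian matrices. At a diagonal matrix with entries $h_i$, its second derivative in the direction $V$ is
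\begin{equation}\label{DK}
\sum\nolimits_{i,j}\frac{\phi'(h_i)-\phi'(h_j)}{h_i-h_j}\,|V_{ij}|^2,
\end{equation}
the quotient being $\phi''(h_i)$ if $h_i=h_j$ (see \cite[Section V.3]{Bh}). As $q>2$, it follows that $\Phi$ is of class $C^2$.

\begin{lemma}\label{hessian}
Let $T\ne0$, let $\ell=D\Phi(T)$, and let $Q$ be the quadratic form $D^2\Phi(T)$. Then, for every matrix $U$,
$$
Q(U)-(p-1)\,Q(iU)\ge(2-p)\,\frac{\ell(U)^2}{\Phi(T)}\,.
$$
\end{lemma}

\begin{proof}
By the singular value decomposition, we may assume that $T$ is diagonal with entries $s_i\ge0$. Then $\widetilde T$ has the eigenvectors $(e_i,\pm e_i)/\sqrt2$, with eigenvalues $\pm s_i$. Write $U=B+iC$ with $B,C$ Hermitian. The entries of $\widetilde U$ in this basis are $\pm B_{ij}$ between vectors of the same sign and $\pm iC_{ij}$ between vectors of opposite signs. Put $m=q-1$. Formula \eqref{DK} yields
$$
Q(U)=q\sum\nolimits_{i,j}\bigl(a_{ij}|B_{ij}|^2+b_{ij}|C_{ij}|^2\bigr),
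$$
where
$$
a_{ij}=\frac{s_i^m-s_j^m}{s_i-s_j}\,,\qquad b_{ij}=\frac{s_i^m+s_j^m}{s_i+s_j}
$$
are extended by continuity. If $s_i/s_j=e^{2\theta}$ with $\theta\ne0$, then $a_{ij}/b_{ij}=\tanh(m\theta)/\tanh\theta$ lies in $[1,m]$. By continuity, $b_{ij}\le a_{ij}\le m\,b_{ij}$ in all cases. Since $iU=-C+iB$ and $p-1=1/m$, we obtain
\begin{equation}\label{sector}
Q(U)\ge(p-1)\,Q(iU)\,.
\end{equation}

Next we remove from $U$ its component along $T$. We denote the bilinear form also by $Q$. By homogeneity, $\ell(T)=q\,\Phi(T)$ and $Q(T,U)=(q-1)\,\ell(U)$. Moreover $D\Phi(T')[iT']=0$ for all $T'$. Differentiating this identity at $T$ in the direction $iU$ gives $Q(iT,iU)=\ell(U)$. With $c=\ell(U)/(q\,\Phi(T))$, it follows that
$$
Q(U-cT)=Q(U)-\frac{(q-1)\,\ell(U)^2}{q\,\Phi(T)}\,,\qquad
Q\bigl(i(U-cT)\bigr)=Q(iU)-\frac{\ell(U)^2}{q\,\Phi(T)}\,.
$$
We conclude by applying \eqref{sector} to $U-cT$, since $q-p=q\,(2-p)$.
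\end{proof}

Let $\gamma_t$ be the centered Gaussian probability density of variance $t$ on $\R$.

\begin{lemma}\label{local}
Let $T\in M_n(\C)$, $x_1,\dots,x_n\in\R$ and $\eps>0$. Then
$$
\|T\|_q^p\le\int_\R\Bigl\|\bigl(T_{ij}\,\gamma_\eps(x_i-x_j-v)^{1/p}\bigr)_{i,j}\Bigr\|_q^p\,dv\,.
$$
\end{lemma}

\begin{proof}
We may assume that $T\ne0$. Put $u_{ij}=x_i-x_j$ and let $\delta$ be the entrywise multiplication by $u_{ij}$. For $\theta\in\R$ and $t\ge0$, set
$$
Z=\Bigl(T_{ij}\,e^{(\theta u_{ij}-t\,u_{ij}^2/2)/p}\Bigr)_{i,j}\,,\qquad\Theta(\theta,t)=\Phi(Z)>0\,.
$$
Let $\ell$ and $Q$ be the derivatives of $\Phi$ at $Z$. Then
$$
\Theta_t=-\frac{\ell(\delta^2Z)}{2p}\,,\qquad\Theta_\theta=\frac{\ell(\delta Z)}p\,,\qquad
\Theta_{\theta\theta}=\frac{Q(\delta Z)+\ell(\delta^2Z)}{p^2}\,.
$$
For real $b$, the matrix $e^{ib\delta}Z$ is conjugate to $Z$ by a diagonal unitary matrix. Differentiating $\Phi(e^{ib\delta}Z)=\Phi(Z)$ twice gives $\ell(\delta^2Z)=Q(i\delta Z)$. Hence, by Lemma \ref{hessian},
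$$
\Theta_t+\tfrac12\,\Theta_{\theta\theta}
=\frac{Q(\delta Z)-(p-1)\,Q(i\delta Z)}{2p^2}
\ge\frac{2-p}2\,\frac{\Theta_\theta^2}\Theta\,.
$$
Equivalently, the function $\Psi=\Theta^{p-1}=\|Z\|_q^p$ satisfies
$$
\Psi_t+\tfrac12\,\Psi_{\theta\theta}\ge0\,.
$$
By homogeneity, $\Psi_t$, $\Psi_\theta$ and $\Psi_{\theta\theta}$ are $O(\Psi)$, and $\Psi$ grows at most exponentially in $\theta$. We may therefore integrate by parts, and we find that $t\mapsto\int\Psi(\theta,t)\,\gamma_t(\theta)\,d\theta$ is nondecreasing. Its limit at $t=0$ is $\|T\|_q^p$. It remains to take $t=1/\eps$, to substitute $\theta=tv$ and to observe that
$$
e^{tvu-tu^2/2}\;t\,\gamma_t(tv)=\gamma_\eps(u-v)\,.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{kernel}]
Let $\cB=L^q(\R;\cS_q)$ and $\kappa(u)=k(\cdot+u,\cdot)$. We must show that $\|T_k\|_q\le A_p\|\kappa\|_{L^p(\R;\cB)}$, and we may assume that the right hand side is finite. By \eqref{rough} and density, it is enough to treat a continuous, compactly supported, matrix valued kernel $k$.

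Fix $\eps>0$, and put $g=\gamma_\eps^{1/p}$ and $k^v(x,y)=k(x,y)\,g(x-y-v)$. For $0<h\le1$, replace $x$ and $y$ in $k$ and in $k^v$ by $h\lfloor x/h\rfloor$ and $h\lfloor y/h\rfloor$. The resulting operators are finite block matrices, to which Lemma \ref{local} applies. As $h\to0$, they converge to $T_k$ and $T_{k^v}$ in $\cS_2$, hence in $\cS_q$. The norms of the latter matrices are $O(e^{-cv^2})$ for some $c>0$, uniformly in $h$. By dominated convergence,
\begin{equation}\label{localop}
\|T_k\|_q\le\Bigl(\int_\R\|T_{k^v}\|_q^p\,dv\Bigr)^{1/p}.
\end{equation}

Now split
$$
k^v(x,y)=g(x-y-v)\,k(y+v,y)+g(x-y-v)\bigl[k(x,y)-k(y+v,y)\bigr].
$$
Since $\|\widehat g\|_q=A_p\|g\|_p=A_p$, the first term defines an operator of norm at most $A_p\|\kappa(v)\|_\cB$ in $\cS_q$, by \eqref{KSS}. We estimate the second term by \eqref{rough}. Then \eqref{localop} becomes
$$
\|T_k\|_q\le A_p\|\kappa\|_{L^p(\R;\cB)}
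+\Bigl(\iint\gamma_\eps(u-v)\,\|\kappa(u)-\kappa(v)\|_\cB^p\,du\,dv\Bigr)^{1/p}.
$$
The last term tends to $0$ with $\eps$, because translations are continuous in $L^p(\R;\cB)$.
\end{proof}

\section{Solvable groups and transference}

\begin{definition}
A Lie group $S$ admits a chain of length $r$ if there are closed subgroups
$$
S=S_0\supset S_1\supset\dots\supset S_r
$$
such that $S_r$ is compact and, for each $j\ge1$, $S_j$ is normal in $S_{j-1}$ with $S_{j-1}/S_j\cong\R$.
\end{definition}

Such a group is amenable, but in general it is not unimodular.

\begin{proposition}\label{solv}
If $S$ admits a chain of length $r$, then every $k\in L^2(S\times S)$ satisfies
$$
\|T_k\|_q\le A_p^{\,r}\,\bigl\|\Delta(y)^{1/p}\,k(gy,y)\bigr\|_{L^p_gL^q_y}\,.
$$
\end{proposition}

\begin{proof}
We argue by induction. The case $r=0$ is \eqref{rough}. Let $r\ge1$ and $N=S_1$. Choose a one--parameter subgroup $(a_t)$ which lifts $S/N\cong\R$. In the coordinates $a_tn$, the left Haar measure of $S$ is $dt\,dn$. The modular function of $N$ is the restriction of $\Delta$, and
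\begin{equation}\label{conj}
\int_N\phi(m)\,dm=\Delta(a_t)\int_N\phi(a_{-t}\,m\,a_t)\,dm\,.
\end{equation}
View $T_k$ as an operator on $L^2(\R;L^2(N))$. Its entry $T_{s,t}$ has the kernel $k(a_sn',a_tn)$. By the induction hypothesis and \eqref{conj}, for almost all $(u,t)$,
\begin{align*}
\|T_{t+u,t}\|_q
&\le A_p^{\,r-1}\bigl\|\Delta(n)^{1/p}\,k(a_{t+u}\,mn,\,a_tn)\bigr\|_{L^p_mL^q_n}\\
&=A_p^{\,r-1}\bigl\|\Delta(a_tn)^{1/p}\,k(a_um\,a_tn,\,a_tn)\bigr\|_{L^p_mL^q_n}\,.
\end{align*}
Apply Theorem \ref{kernel}, and then exchange $L^q_t$ and $L^p_m$ by Minkowski's inequality. This gives the claim, with $g=a_um$ and $y=a_tn$.
\end{proof}

The next lemma bounds the Plancherel norm by a Schatten norm. It holds without any amenability assumption.

\begin{lemma}\label{transfer}
Let $G$ be unimodular and let $f\in C_c(G)$. Let $u_1,u_2\ge0$ be bounded functions with compact support such that $\|u_1\|_2=\|u_2\|_2=1$. Assume that $u_2$ is bounded below on $\{u_2>0\}$, and that $u_2(y)>0$ whenever $u_1(x)f(xy^{-1})\ne0$. Then
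$$
\|L_f\|_q\le\|Y_f\|_q\,,
$$
where $Y_f$ is the operator on $L^2(G)$ with kernel $u_1(x)\,f(xy^{-1})\,u_2(y)^{2/q-1}$. All powers of $u_2$ are set equal to $0$ where $u_2$ vanishes.
\end{lemma}

\begin{proof}
For a Hilbert--Schmidt operator $Y$ on $L^2(G)$, with kernel $Y(x,y)$, define $\Lambda_\zeta Y=L_h$, where
$$
h(g)=\int_Gu_1(gy)\,Y(gy,y)\,u_2(y)^\zeta\,dy\,.
$$
The function $h$ is supported in a fixed compact set. By the Cauchy--Schwarz inequality,
$$
\|h\|_2\le\|u_2^\zeta\|_\infty\,\|Y\|_2\,.
$$
Hence $\Lambda_\zeta$ is an entire family as in Lemma \ref{interp}, and it satisfies the required bound for $\Re\zeta=0$.

Let $\Re\zeta=1$ and $\phi,\psi\in C_c(G)$. For $z\in G$, put
$$
\phi_z(y)=u_2(y)^\zeta\,\phi(yz)\,,\qquad\psi_z(x)=u_1(x)\,\psi(xz)\,.
$$
In the integral $\langle L_h\phi,\psi\rangle=\iint h(g)\,\phi(z')\,\overline{\psi(gz')}\,dg\,dz'$, insert the definition of $h$ and substitute $z'=yz$, $x=gy$. We obtain
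$$
\langle L_h\phi,\psi\rangle=\int_G\langle Y\phi_z,\psi_z\rangle\,dz\,.
$$
As $\int\|\phi_z\|_2^2\,dz=\|\phi\|_2^2$ and $\int\|\psi_z\|_2^2\,dz=\|\psi\|_2^2$, this implies $\|L_h\|_\infty\le\|Y\|_\infty$.

Thus Lemma \ref{interp} applies. For $Y=Y_f$ and $\zeta=1-2/q$, the support assumption gives $h(g)=f(g)\int u_1(gy)^2\,dy=f(g)$.
\end{proof}

\begin{theorem}\label{upper}
Let $G$ be a unimodular Lie group. If $G$ has a closed subgroup $S$ which admits a chain of length $r$, then $H_p(G)\le A_p^{\,r}$.
\end{theorem}

\begin{proof}
Let $X=G/S$. Choose a Borel section $\sigma:X\to G$ which maps compact sets to relatively compact sets. The Haar measure of $G$ is invariant under right translations by $S$. In the coordinates $x=\sigma(\xi)s$, it is therefore of the form
$$
dx=d\xi\;\Delta(s)^{-1}ds\,,
$$
where $\Delta$ is the modular function of $S$. The measure $d\xi$ is finite on compact sets and positive on nonempty open sets.

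Let $f\in C_c(G)$ with $\|f\|_p=1$, and let $\eps>0$. For $\xi,\eta\in X$ and $g\in S$, put
$$
f_{\xi,\eta}(g)=f\bigl(\sigma(\xi)\,g\,\sigma(\eta)^{-1}\bigr),\qquad
w(\xi,\eta)=\int_S|f_{\xi,\eta}(g)|^p\,dg\,.
$$
If $x=\sigma(\xi)s$ and $y=\sigma(\eta)s'$, then $f(xy^{-1})=f_{\xi,\eta}(ss'^{-1})$. The substitution $y=\sigma(\eta)g^{-1}$ shows that
\begin{equation}\label{row}
\int_Xw(\xi,\eta)\,d\eta=\int_G|f(\sigma(\xi)\,y^{-1})|^p\,dy=1\,.
\end{equation}

Let us choose the weights. Fix a compact set $E\subset X$ with nonempty interior and put $E'=(\supp f)^{-1}E$. If $\xi\in E$, then $f_{\xi,\eta}=0$ unless $\eta\in E'$. The functions $f_{\xi,\eta}$ with $(\xi,\eta)\in E\times E'$ are supported in one compact set $C\subset S$, which we take to contain the identity. In particular $w$ is bounded on $E\times E'$. Consider the probability densities
$$
\mu_1=\frac{\one_E}{|E|}\,,\qquad
\mu_2(\eta)=\frac1{1+\eps}\Bigl(\int_Xw(\xi,\eta)\,\mu_1(\xi)\,d\xi+\eps\,\frac{\one_{E'}(\eta)}{|E'|}\Bigr)
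$$
on $X$. The density $\mu_2$ is bounded above and below on $E'$ and vanishes elsewhere. Take $F\subset S$ as in \eqref{leptin}, put $F'=C^{-1}F$, and define
$$
u_1(x)^2=\mu_1(\xi)\,\Delta(s)\,\frac{\one_F(s)}{|F|}\,,\qquad
u_2(y)^2=\mu_2(\eta)\,\Delta(s')\,\frac{\one_{F'}(s')}{|F'|}\,.
$$
If $u_1(x)f(xy^{-1})\ne0$, then $\eta\in E'$ and $s'\in C^{-1}s\subset F'$. Thus Lemma \ref{transfer} applies, and it remains to estimate $\|Y_f\|_q$.

Dividing functions by $(\mu_1\Delta)^{1/2}$ in the variable $x$, and by $(\mu_2\Delta)^{1/2}$ in the variable $y$, we identify $Y_f$ with an operator
$$
L^2\bigl(E',\mu_2\,d\eta\,;L^2(S)\bigr)\longrightarrow L^2\bigl(E,\mu_1\,d\xi\,;L^2(S)\bigr)
$$
which has the same nonzero singular values. Its entry $Y_{\xi,\eta}$ is the operator on $L^2(S)$ with kernel
$$
|F|^{-1/2}\,|F'|^{1/2-1/q}\,\mu_2(\eta)^{-1/p}\;\one_F(s)\,f_{\xi,\eta}(ss'^{-1})\,\Delta(s')^{-1/p}.
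$$
The last factor cancels the modular function in Proposition \ref{solv}, and $\|\one_F(g\,\cdot)\|_q=|F|^{1/q}$ for every $g\in S$. Therefore
$$
\|Y_{\xi,\eta}\|_q\le A_p^{\,r}\,(1+\eps)^{1/2-1/q}\,W(\xi,\eta)^{1/p},\qquad
W(\xi,\eta)=\frac{w(\xi,\eta)}{\mu_2(\eta)}\,.
$$
By \eqref{row} and the definition of $\mu_2$,
$$
\int_{E'}W(\xi,\eta)\,\mu_2(\eta)\,d\eta=1\,,\qquad
\int_EW(\xi,\eta)\,\mu_1(\xi)\,d\xi\le1+\eps\,.
$$
Both measures have total mass one, so \eqref{FR} gives $\|Y_f\|_q\le(1+\eps)\,A_p^{\,r}$. We conclude by letting $\eps\to0$.
\end{proof}

\section{The best constant}

\begin{theorem}\label{best}
Let $G$ be a connected unimodular Lie group with radical $R$, and let $K$ be a maximal compact subgroup. Assume that $G/R$ has finite center. Then
$$
H_p(G)=A_p^{\,\dim G-\dim K}\qquad\forall\;1<p<2\,.
$$
The constant is already optimal on $K$--biinvariant functions.
\end{theorem}

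The lower bound comes from a contraction argument, close in spirit to \cite{CMMP}.

\begin{lemma}\label{lower}
Let $K$ be a compact subgroup of a connected unimodular Lie group $G$, and let $d=\dim G/K$. The supremum of $\|L_f\|_q/\|f\|_p$ over the $K$--biinvariant functions $f\in C_c(G)$ is at least $A_p^{\,d}$.
\end{lemma}

\begin{proof}
If $d=0$, take $f=1$. Otherwise, equip $G/K$ with an invariant Riemannian metric and let $o$ be the base point. Normalize the Haar measure so that it projects to the Riemannian volume. For a nonzero real radial function $\phi\in C_c(\R^d)$, also viewed as a function of the radius, set
$$
f_\eps(g)=\eps^{-d}\,\phi\bigl(\dist(go,o)/\eps\bigr).
$$
Then $f_\eps$ is biinvariant and $T_\eps=L_{f_\eps}$ is self--adjoint. For every integer $m\ge2$,
$$
\tau(T_\eps^m)=f_\eps^{*m}(e)
=\int_{(G/K)^{m-1}}\prod_{j=1}^m\eps^{-d}\,\phi\bigl(\dist(x_{j-1},x_j)/\eps\bigr)\,dx_1\dots dx_{m-1}\,,
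$$
where $x_0=x_m=o$. Rescaling normal coordinates at $o$ by $\eps$, we obtain
$$
\eps^d\,\tau(T_\eps^m)\to\phi^{*m}(0)=\int_{\R^d}\widehat\phi^{\;m},\qquad
\eps^{d/q}\|f_\eps\|_p\to\|\phi\|_p\,,\qquad\|f_\eps\|_1\to\|\phi\|_1
$$
as $\eps\to0$. The spectra of the $T_\eps$ thus lie in a fixed compact interval, which we take to contain the range of $\widehat\phi$. Write $|t|^q=t^2|t|^{q-2}$ and approximate $|t|^{q-2}$ uniformly by polynomials on this interval. It follows that $\eps^d\,\tau(|T_\eps|^q)\to\|\widehat\phi\|_q^q$. Hence $\|T_\eps\|_q/\|f_\eps\|_p\to\|\widehat\phi\|_q/\|\phi\|_p$. Finally, let $\phi$ tend to a Gaussian in $L^p(\R^d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{best}]
By Theorem \ref{upper} and Lemma \ref{lower}, we only have to find a closed subgroup $S$ with a chain of length $r(G)$. If $G$ is semisimple, with Iwasawa decomposition $G=KAN$, we take $S=AN$. This group is solvable and simply connected, so it has a chain of length $\dim AN=r(G)$.

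In general, let $AN$ be the corresponding subgroup of $G/R$ and let $B$ be its preimage in $G$. The group $B$ is closed, connected and solvable. Since $G/R$ has finite center, $r(G/R)=\dim AN$, and \eqref{index} gives $r(B)=r(G)$. The closure $B'$ of the commutator subgroup of $B$ is connected and nilpotent. Its maximal compact subgroup $T$ is central in $B'$, and $B'/T$ is simply connected. Hence $B'$ has a chain of length $r(B')$. Write $B/B'\cong\R^a\times\mathbb T^b$ and let $S$ be the preimage of $\R^a$ in $B$. Then $S$ has a chain of length $a+r(B')=r(B)$.
\end{proof}

\begin{corollary}
Let $G/K$ be a Riemannian symmetric space of noncompact type and of dimension $d$. Let $\widetilde f(\lambda,b)$ be the Helgason Fourier transform of $f\in C_c(G/K)$, and let $\nu$ be the Plancherel measure on the positive Weyl chamber. Then
$$
\Bigl(\int\|\widetilde f(\lambda,\cdot)\|_{L^2(K/M)}^q\,d\nu(\lambda)\Bigr)^{1/q}\le A_p^{\,d}\,\|f\|_p\,.
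$$
The constant is optimal, even for the spherical transform of $K$--invariant functions.
\end{corollary}

\begin{proof}
Take $G$ connected with finite center, and view $f$ as a right $K$--invariant function on $G$. Only the spherical principal series contributes to $\|L_f\|_q$. In these representations $f$ acts by operators of rank at most one, whose norms are $\|\widetilde f(\lambda,\cdot)\|_{L^2(K/M)}$. Thus the left hand side equals $\|L_f\|_q$.
\end{proof}

\begin{remark}
We do not determine $H_p(G)$ when $G/R$ has infinite center. For the universal cover of $SL(2,\R)$, Theorem \ref{upper} and Lemma \ref{lower} give only $A_p^{\,3}\le H_p(G)\le A_p^{\,2}$.
\end{remark}

\section{The Jacobi transform}

Let $d\ge2$ be a real number. Put $n=d-1$, $\rho=n/2$, $\alpha=d/2-1$, and $\omega_d=2\pi^{d/2}/\Gamma(d/2)$. Consider the Jacobi functions
$$
\varphi_\lambda(r)=\varphi_\lambda^{(\alpha,-1/2)}(r)
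={}_2F_1\Bigl(\frac{\rho+i\lambda}2,\frac{\rho-i\lambda}2;\alpha+1;-\sinh^2r\Bigr)
$$
and the measures
$$
dm(r)=\omega_d\,(\sinh r)^n\,dr\,,\qquad
d\nu(\lambda)=\frac{\omega_d}{(2\pi)^d}\,\Bigl|\frac{\Gamma(\rho+i\lambda)}{\Gamma(i\lambda)}\Bigr|^2d\lambda
$$
on $(0,\infty)$. The Jacobi transform $\mathcal Jf(\lambda)=\int f\,\varphi_\lambda\,dm$ is unitary from $L^2(m)$ onto $L^2(\nu)$ (see \cite{Ko}).

\begin{theorem}\label{jacobi}
The norm of $\mathcal J:L^p(m)\to L^q(\nu)$ is $A_p^{\,d}$.
\end{theorem}

We need two published facts. Let $j_\mu$ be the Bessel function normalized by $j_\mu(0)=1$, and let $d\sigma_n(v)=\omega_nv^{n-1}dv$. The Hankel transform
$$
\mathcal F_ng(\xi)=\int_0^\infty g(v)\,j_{n/2-1}(2\pi v\xi)\,d\sigma_n(v)
$$
is a unitary involution of $L^2(\sigma_n)$. For every real $n\ge1$, it satisfies
\begin{equation}\label{hankel}
\|\mathcal F_ng\|_{L^q(\sigma_n)}\le A_p^{\,n}\,\|g\|_{L^p(\sigma_n)}\,,
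\end{equation}
with equality for Gaussians (see \cite{Fi}, and \cite{Be} for integer $n$).

The second fact is the addition formula in horospherical coordinates. For $a,v>0$, define $r=r(a,v)$ by $\cosh r=(1+a^2+v^2)/(2a)$. For $\lambda>0$, let $\psi_\lambda(\xi)$ be a real multiple of the Macdonald function $\mathrm K_{i\lambda}(2\pi\xi)$ with norm one in $L^2(\sigma_n)$. Then
\begin{equation}\label{addition}
\varphi_\lambda(r(a,v))=\int_0^\infty a^{n/2}\,\psi_\lambda(a\xi)\,\psi_\lambda(\xi)\,j_{n/2-1}(2\pi v\xi)\,d\sigma_n(\xi)\,.
\end{equation}
Indeed, by \cite[6.578]{GR}, the integral is a constant multiple of $(\sinh r)^{-\alpha}P^{-\alpha}_{i\lambda-1/2}(\cosh r)$, hence of $\varphi_\lambda(r)$. The constant is found by taking $a=1$ and $v=0$.

\begin{proof}[Proof of Theorem \ref{jacobi}]
Let $dM=a^{-n-1}da\,d\sigma_n(v)$. In the coordinates
$$
a=(\cosh r-\sinh r\cos\chi)^{-1},\qquad v=a\sinh r\sin\chi\qquad(0<\chi<\pi),
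$$
we have $dM=\omega_n(\sinh r)^n(\sin\chi)^{n-1}dr\,d\chi$. Hence the image of $M$ under $r(a,v)$ is $m$.

Let $\cH=L^2((0,\infty),d\xi/\xi)$ and $D(\xi)=\omega_n\xi^n$. The functions $e_\lambda=D^{1/2}\psi_\lambda$ are unit vectors of $\cH$. For $F\in L^2(M)$, let $\widetilde F(a,\xi)$ be its Hankel transform in $v$, and define a kernel $k_F$ by
$$
k_F(\xi,a\xi)=a^{-n}\,\widetilde F(a,\xi)\,.
$$
The map $F\mapsto k_F(\xi,\eta)\,D(\eta)^{1/2}$ is unitary from $L^2(M)$ onto the space of Hilbert--Schmidt kernels on $\cH$.

Suppose that $F$ vanishes for $a$ outside a compact subset of $(0,\infty)$. Since $\psi_\lambda\in L^2\cap L^4(\sigma_n)$, formula \eqref{addition} and Parseval's identity give
\begin{equation}\label{coeff}
\iint k_F(\xi,\eta)\,e_\lambda(\eta)\,e_\lambda(\xi)\,\frac{d\xi}\xi\,\frac{d\eta}\eta
=\int F(a,v)\,\varphi_\lambda(r(a,v))\,dM\,,
\end{equation}
both integrals being absolutely convergent. If $F$ also has bounded support in $v$, the right hand side is the Jacobi transform of the average of $F$ over $\chi$. Its norm in $L^2(\nu)$ is then at most $\|F\|_2$. By truncation and Fatou's lemma, this bound holds without the restriction on $v$.

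Fix a compact interval $I\subset(0,\infty)$ and let $\cH_I$ be the subspace of functions supported in $I$. For $Y\in\cS_2(\cH_I)$, set
$$
\Lambda_\zeta Y(\lambda)=\bigl\langle YD^{(\zeta-1)/2}\,\one_Ie_\lambda,\one_Ie_\lambda\bigr\rangle\,.
$$
Clearly $\|\Lambda_\zeta Y\|_\infty\le\|YD^{(\zeta-1)/2}\|_\infty$. The kernel of $YD^{(\zeta-1)/2}$ is of the form $k_F$, with $F$ as in \eqref{coeff} and $\|F\|_2=\|YD^{\zeta/2}\|_2$. Thus $\|\Lambda_\zeta Y\|_{L^2(\nu)}\le\|YD^{\zeta/2}\|_2$. Lemma \ref{interp}, with $\cM=L^\infty(\nu)$, yields
$$
\|\Lambda_{1-2/q}Y\|_{L^q(\nu)}\le\|Y\|_q\,.
$$

Now let $f\in C_c([0,\infty))$ and $F(a,v)=f(r(a,v))$. Let $Y$ be the operator with kernel $k_F(\xi,\eta)\,D(\eta)^{1/q}$ on $I\times I$. By Theorem \ref{kernel} in the variables $\log\xi$, $\log\eta$, and by \eqref{hankel},
$$
\|Y\|_q\le A_p\Bigl(\int_0^\infty\|\widetilde F(a,\cdot)\|_{L^q(\sigma_n)}^p\,a^{-n-1}da\Bigr)^{1/p}
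\le A_p^{\,d}\,\|F\|_{L^p(M)}=A_p^{\,d}\,\|f\|_{L^p(m)}\,.
$$
As $I$ increases to $(0,\infty)$, the functions $\Lambda_{1-2/q}Y$ converge pointwise to $\mathcal Jf$, by \eqref{coeff}. The upper bound follows from Fatou's lemma.

The lower bound is obtained in the rational limit, as the Dunkl kernel is in \cite{AAS}. Let $\phi\in C_c([0,\infty))$ and $f_\eps(r)=\eps^{-d}\phi(r/\eps)$. As $\eps\to0$, we have $\varphi_{\lambda/\eps}(\eps r)\to j_\alpha(\lambda r)$ and $|\varphi_{\lambda/\eps}|\le1$. Hence $\mathcal Jf_\eps(2\pi\xi/\eps)\to\mathcal F_d\phi(\xi)$. By Stirling's formula, the density of $\eps^d\,d\nu(2\pi\xi/\eps)$ tends to that of $d\sigma_d(\xi)$. Fatou's lemma gives
$$
\liminf_{\eps\to0}\frac{\|\mathcal Jf_\eps\|_{L^q(\nu)}}{\|f_\eps\|_{L^p(m)}}
\ge\frac{\|\mathcal F_d\phi\|_{L^q(\sigma_d)}}{\|\phi\|_{L^p(\sigma_d)}}\,.
$$
It remains to let $\phi$ tend to a Gaussian.
\end{proof}

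\begin{remark}
By the quadratic transformation $\varphi_\lambda^{(\alpha,-1/2)}(2r)=\varphi_{2\lambda}^{(\alpha,\alpha)}(r)$, the best constant is also $A_p^{\,2\alpha+2}$ for the Jacobi transforms with $\alpha=\beta\ge0$. Theorem \ref{best} gives the same value for the pairs $(\alpha,\beta)$ of all rank one symmetric spaces. The remaining pairs are not treated here.
\end{remark}

\end{document}
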